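\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumitem,geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newlist{steps}{itemize}{1}
\setlist[steps]{label=$\triangleright$,wide,labelindent=0pt}

\title{Subadditive ergodic theorems for amenable groups and multi-indexed arrays with an application to log-likelihoods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Kingman's subadditive ergodic theorem for actions of an arbitrary countable amenable group. For monotone processes, almost sure convergence holds along every F\o lner family along which it holds for ordinary sums, with no additional moment condition. This covers all tempered sequences, and also $n\times T$ arrays in which $n$ and $T$ grow at unrelated speeds. Without monotonicity, convergence holds under Tempelman's condition alone, and we determine all the families of boxes of $\Z^d$ along which it holds. These results settle a conjecture made by Smythe in 1976: an $L(\log L)^{d-1}$ condition gives unrestricted convergence for monotone processes, but not for general or for strongly subadditive ones. As an application, we obtain the Shannon--McMillan--Breiman theorem along unrestricted boxes.
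\end{abstract}

\section{Introduction}

Subadditive ergodic theory, which began with Kingman (1968), provides laws of large numbers for quantities that are not sums. With a multidimensional index, subadditivity has served to count percolation clusters (Grimmett, 1976), to study spatial systems of statistical mechanics (Nguyen, 1979), to homogenize random functionals (Dal Maso and Modica, 1986) and to define the entropy of random dynamical systems (Dooley and Zhang, 2015).

For sums, the admissible observation windows are very flexible. Lindenstrauss (2001) proved the pointwise ergodic theorem in every amenable group, along tempered F\o lner sequences. In $\Z^d$, the theorem of Dunford (1951) and Zygmund (1951) lets the sides of a box grow independently, for summands in $L(\log L)^{d-1}$. Franchi and Truquet (2024) recently used this last result to study binary panel data with $n$ sites and $T$ dates, with no relation between $n$ and $T$.

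Much less is known for subadditive processes. Smythe (1976) obtained convergence in mean over boxes, and almost sure convergence within sectors for strongly subadditive processes. He conjectured that an $L(\log L)^{d-1}$ integrability condition would give almost sure convergence when the sides grow freely. Akcoglu and Krengel (1981) removed strong subadditivity, but for boxes comparable to a nested family; see also Krengel and Pyke (1987). For amenable groups, Dooley, Golodets and Zhang (2014) need F\o lner sets that tile the group and satisfy a growth condition of Tempelman type. Some amenable groups, such as the lamplighter group, have no sequence with this growth condition (Lindenstrauss, 2001). Pogorzelski (2013) treats general amenable groups, for processes that are additive up to boundary terms. To our knowledge, two problems have thus remained open: Smythe's conjecture, and a pointwise subadditive theorem valid in all amenable groups.

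\medskip
Our setting is the following. A countably infinite group $G$, with identity $e$, acts on a probability space $(\Omega,\mathcal A,\P)$ by measure-preserving maps. To each finite set $A\subset G$ is attached a real random variable $D(A)=D(A,\omega)$, with $D(\emptyset)=0$ and
\begin{equation}\label{sub}
D(A\cup B)\leqslant D(A)+D(B)\quad\text{when }A\cap B=\emptyset .
\end{equation}
The sums
\[
S_Af(\omega)=\sum_{g\in A}f(g\omega)
\]
give equality in \eqref{sub}. The question is the almost sure behavior of $D(F)/|F|$ when the window $F$ becomes large.

\medskip
We obtain three groups of results.

First, for monotone processes, the subadditive theorem holds along exactly the same windows as the additive one. This gives Kingman's theorem in every countable amenable group, and Smythe's conjecture for monotone processes. The same proof treats non-monotone processes under Tempelman's condition, with no tiling assumption.

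Secondly, we characterize the families of boxes along which all subadditive processes converge. Unrestricted boxes are not among them, even for bounded processes, so that Smythe's conjecture is false in general. It is also false for strongly subadditive processes with uniformly bounded exponential moments.

Finally, we deduce from the first result that the normalized log-likelihood of a discrete stationary field converges almost surely along unrestricted boxes.

\medskip
We start from the idea of Franchi and Truquet (2024) that the additive multiparameter theorem is the only tool needed to free $n$ from $T$. Since $D$ is not a sum, we apply that theorem to an auxiliary function, namely the probability that a site is covered by a random packing of windows on which $D$ is abnormally small. As in their construction of non-ergodic stationary solutions, a conditional lower bound then becomes a positive frequency given the invariant sigma-field. The new point is that such a packing need not cover most of the group. Any density that stays bounded below as the windows grow is enough to improve an almost optimal additive upper bound for $D$, which is impossible.

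Several ingredients are classical. Filling space with blocks on which $D$ is small comes from Katznelson and Weiss (1982) and Steele (1989). Greedy selection with small overlaps goes back to de Possel (1936), and is central in C\'ordoba and Fefferman (1975) and Ornstein and Weiss (1983, 1987). Randomized coverings were used by Lindenstrauss (2001).

Section \ref{s2} contains the general theorem. Section \ref{s3} deals with boxes and with Smythe's conjecture, and Section \ref{s4} with applications. All proofs are in Section \ref{s6}, which ends with the statements of the two additive theorems that we use.

\section{Existence of almost sure limits}\label{s2}

\subsection{A general result for subadditive processes}

We denote by $\I$ the sigma-field of invariant events. For finite sets $K,A\subset G$, put
\[
\partial_KA=\{x\in G:\ Kx\cap A\neq\emptyset\ \text{ and }\ Kx\not\subset A\}.
\]
To treat sequences and multi-indexed windows together, we consider a decreasing sequence $\F=(\F_n)_{n\geqslant1}$ of non-empty collections of non-empty finite subsets of $G$. We write
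\[
\limsup_F a(F)=\inf_n\sup_{F\in\F_n}a(F),
\]
and define $\liminf_F$ and $\lim_F$ accordingly. We call $\F$ a \emph{F\o lner scheme} if $\lim_F|\partial_KF|/|F|=0$ for every finite $K$. A F\o lner sequence $(F_j)_{j\geqslant 1}$ corresponds to $\F_n=\{F_j:j\geqslant n\}$. An integrable function $f$ is called \emph{good} if
\[
\lim_F\frac{S_Ff}{|F|}=\E(f\mid\I)\quad\text{a.s.}
\]
A F\o lner scheme being fixed, the following assumptions will be combined in two ways.

\begin{enumerate}[label=\textbf{A\arabic*}]
\item $D(Ag,\omega)=D(A,g\omega)$ for all finite $A$ and all $g\in G$.
\item Inequality \eqref{sub} holds.
\item $D(A)\leqslant D(B)$ whenever $A\subset B$.
\item Every bounded measurable function is good.
\item $D(\{e\})\leqslant\psi$ for some good function $\psi$.
\item $D(\{e\})$ is integrable, and the scheme comes from a sequence such that, for some constant $C_0$,
\[
\Big|\bigcup_{i\leqslant j}F_i^{-1}F_j\Big|\leqslant C_0|F_j|,\qquad j\geqslant1 .
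\]
\end{enumerate}

Assumptions \textbf{A1-A2} define a stationary subadditive process. Assumptions \textbf{A4-A5} only concern sums, and only the given action. They say nothing on the geometry of the windows. The inequality in \textbf{A6} is Tempelman's condition. Since $G$ is countable, it makes no difference whether \textbf{A1-A3} hold everywhere or almost surely.

\begin{theo}\label{main}\hfill
\begin{enumerate}[label=\arabic*)]
\item Under \emph{\textbf{A1-A5}}, there is an invariant integrable random variable $\gamma$ such that
\[
\lim_F\frac{D(F)}{|F|}=\gamma\quad\text{a.s. and in }L^1 .
\]
\item Under \emph{\textbf{A1}}, \emph{\textbf{A2}} and \emph{\textbf{A6}}, the ratios $D(F_j)/|F_j|$ converge almost surely to an invariant random variable $\gamma$ with values in $[-\infty,\infty)$.
\end{enumerate}
In each case, $\gamma$ does not depend on the scheme.
\end{theo}

\paragraph{Notes.}
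\begin{enumerate}
\item For $f\geqslant0$, the process $A\mapsto S_Af$ satisfies \textbf{A1-A3}. Hence point 1) is an equivalence: for a given action, all monotone subadditive processes with $D(\{e\})$ bounded converge along $\F$ if and only if all bounded sums do.
\item In point 1), monotonicity is needed only up to a sum. If $D(A)\leqslant D(A\cup\{g\})+h(g\omega)$ for $g\notin A$, with $h$ good, the result applies to $D(A)+S_Ah$.
\item Let a stationary process be defined only on the boxes of $\Z^d$, and be subadditive for partitions of a box into boxes. It extends to a process satisfying \textbf{A1-A2}, by minimizing over the partitions of $A$ into boxes. Point 2) therefore contains Kingman's theorem and the discrete theorem of Akcoglu and Krengel (1981). If the process is nonnegative and subadditive for coverings by boxes, minimizing over coverings gives an extension that also satisfies \textbf{A3}.
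\end{enumerate}

\subsection{Specific results for tempered sequences}

A F\o lner sequence is \emph{tempered} if the inequality in \textbf{A6} holds with the union restricted to $i<j$. Every F\o lner sequence has a tempered subsequence. Theorems \ref{main} and \ref{lind} give the following result.

\begin{cor}\label{amen}
Let $G$ be any countably infinite amenable group and $(F_j)$ a tempered F\o lner sequence. If $D$ satisfies \emph{\textbf{A1-A3}} and $\E D(\{e\})<\infty$, then $D(F_j)/|F_j|$ converges almost surely and in $L^1$ to an invariant limit.
\end{cor}

Monotonicity cannot be removed from this statement, even in $\Z$ and without randomness.

\begin{prop}\label{temp}
There exist a tempered F\o lner sequence $(F_j)$ in $\Z$ and a non-random $D$ satisfying \emph{\textbf{A1-A2}} and $0\leqslant D(A)\leqslant|A|$, such that $D(F_j)/|F_j|$ does not converge.
\end{prop}

\section{Laws of large numbers for panel type arrays}\label{s3}

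In this section $G=\Z^d$. For $t\in(\N^*)^d$, we write
\[
R_t=\prod_{a=1}^d\{0,\ldots,t_a-1\},\qquad |t|=t_1\cdots t_d,\qquad \min t=\min_at_a .
\]
A panel with $n$ sites and $T$ dates corresponds to $d=2$ and $t=(n,T)$.

\subsection{Monotone processes}

We apply Theorem \ref{main} to the scheme $\F_n=\{R_t:\min t\geqslant n\}$, for which Theorem \ref{dz} gives \textbf{A4-A5}.

\begin{cor}\label{boxes}
Suppose that $D$ satisfies \emph{\textbf{A1-A3}} and that $f_0=D(\{0\})$ satisfies $\E\big[f_0(\log^+f_0)^{d-1}\big]<\infty$. Then $D(R_t)/|t|$ converges almost surely and in $L^1$ as $\min t\to\infty$.
\end{cor}

\paragraph{Note.} This is the conclusion conjectured by Smythe. The moment condition is optimal, since it is already necessary for sums of i.i.d. variables (Smythe, 1973).

\subsection{Processes without monotonicity}

Let $\T\subset(\N^*)^d$ be such that all the sets $\T_n=\{t\in\T:\min t\geqslant n\}$ are non-empty. Convergence along $\T$ refers to the scheme $\F_n=\{R_t:t\in\T_n\}$. The \emph{shape} of $t$ is the vector $(\lfloor\log_2t_a\rfloor)_{1\leqslant a\leqslant d}$, and shapes are ordered coordinatewise. We call $\T$ \emph{thin} if there are $n$ and $w$ such that $\T_n$ contains no more than $w$ points with pairwise incomparable shapes.

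\begin{theo}\label{dich}
The following assertions are equivalent. The last three are understood for every measure-preserving action of $\Z^d$.
\begin{enumerate}[label=\roman*)]
\item $\T$ is thin.
\item For every $D$ satisfying \emph{\textbf{A1-A2}} with $D(\{0\})$ integrable, $D(R_t)/|t|$ converges almost surely along $\T$, in $[-\infty,\infty)$.
\item The same holds for every such $D$ with $0\leqslant D(A)\leqslant|A|$.
\item Every integrable function is good along $\T$.
\end{enumerate}
\end{theo}

For $d\geqslant2$, the set $(\N^*)^d$ is not thin. Hence no integrability condition, not even boundedness, ensures unrestricted convergence for subadditive processes. Smythe's conjecture can also be read as a statement on strongly subadditive processes, and the next result disproves it in that form.

\begin{prop}\label{strong}
Let $d\geqslant2$. There is a process $D\leqslant0$, generated by an i.i.d. field and satisfying \emph{\textbf{A1}}, with the following properties.
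\begin{enumerate}[label=\roman*)]
\item $D(A\cup B)+D(A\cap B)\leqslant D(A)+D(B)$ for all finite $A,B$.
\item Each $D(A)$ is bounded, and $\sup_t\E\exp\big(|D(R_t)|/|t|\big)<\infty$.
\item $\liminf_{\min t\to\infty}D(R_t)/|t|=-\infty$ almost surely. In particular, $D(R_t)/|t|$ does not converge almost surely.
\end{enumerate}
\end{prop}

\paragraph{Notes.}
\begin{enumerate}
\item The link between incomparable rectangles and the failure of $L^1$ differentiation of integrals is due to Stokolos (1988), and we adapt his construction. Theorem \ref{dich} shows that the same obstruction governs subadditive processes, already in the bounded case.
\item The counterexample for iii) in Theorem \ref{dich} is simply $D(A)=(|A|-S_Af)^+$, for a suitable $f\geqslant 0$. Removing one site may increase this process by an amount that has no bounded control. This is what \textbf{A3} excludes.
\end{enumerate}

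\section{Applications}\label{s4}

\subsection{Log-likelihoods of discrete fields}

We return to a general group $G$. Let $X$ be a random variable with values in a countable set $E$. Put $X_A=(X(g\omega))_{g\in A}$, let $\mu_A$ be the distribution of $X_A$, and define
\[
L(A)=-\log\mu_A(X_A).
\]
This process is in general not subadditive, but it is close to a monotone subadditive one.

\begin{theo}\label{smb}
Suppose that \emph{\textbf{A4}} holds, that $L(\{e\})$ is good, and that $\sum_{F\in\F_1}\mathrm e^{-\lambda|F|}<\infty$ for all $\lambda>0$. Then $L(F)/|F|$ converges almost surely and in $L^1$ to an invariant random variable, whose mean is the entropy rate of the field.

In particular, for every stationary field on $\Z^d$ with finitely many states, $L(R_t)/|t|$ converges almost surely as $\min t\to\infty$.
\end{theo}

\paragraph{Notes.}
\begin{enumerate}
\item The pointwise versions of the Shannon--McMillan--Breiman theorem on $\Z^d$ that we know use nested or tempered sequences (Ornstein and Weiss, 1983; Lindenstrauss, 2001; see Hamdan, Parry and Thouvenot, 2007, for densities along cubes). These cannot cover unrestricted boxes, along which the $L^1$ ergodic theorem fails.
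\item In the panel models of Franchi and Truquet (2024), the binary responses form a stationary field on $\Z^2$. When the covariates are not observed, the exact log-likelihood is not a sum of stationary terms. Theorem \ref{smb} gives its almost sure behavior at the true parameter, for arbitrary growth of $n$ and $T$.
\end{enumerate}

\subsection{Counting and covering problems}

Corollaries \ref{amen} and \ref{boxes} apply directly to the two following processes, which satisfy \textbf{A1-A3} with $D(\{e\})$ bounded.

Let $E$ be finite and let $\mathcal X(\omega)\subset E^G$ be a non-empty random closed set, such that $\mathcal X(g\omega)=\{(x_{ag})_{a\in G}:x\in\mathcal X(\omega)\}$. One may think of the configurations allowed by a stationary random environment. Take for $D(A)$ the logarithm of the number of restrictions to $A$ of elements of $\mathcal X(\omega)$. Our results show that the entropy of $\mathcal X(\omega)$ can be read from a single realization of the environment.

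Next, consider a stationary absence-presence field, and give each finite set a nonnegative cost which is invariant under right translations. Take for $D(A)$ the infimum of the total cost of a family of sets covering the occupied sites of $A$. The covering sets may be arbitrarily large, and no boundary estimate is required.

\section{Conclusion}

For monotone processes, the passage from sums to subadditive quantities costs nothing, either in the choice of the windows or in integrability. This yields Kingman's theorem in all countable amenable groups and for arrays with unrestricted growth. Without monotonicity, Tempelman's condition suffices, and for boxes the admissible families are exactly the thin ones.

Some questions are left open. We do not characterize the admissible windows for non-monotone processes in a general group, where Proposition \ref{temp} shows that the $L^1$ additive theorem is not enough. We have only considered discrete groups. Finally, our argument proceeds by contradiction and gives no rate of convergence.

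\section{Supplementary material}\label{s6}

\subsection{Proof of Theorem \ref{main}}

The set $\partial_KA$ increases with $K$, and $\partial_K(Ac)=(\partial_KA)c$. We also have
\begin{equation}\label{bd}
kA\,\triangle\,A\subset\partial_{\{e,k^{-1}\}}A,\qquad
\partial_K\Big(A\setminus\bigcup_iT_i\Big)\subset\partial_KA\cup\bigcup_i\partial_KT_i .
\end{equation}
For the second inclusion, suppose that $Kx$ meets $A\setminus\bigcup_iT_i$ without being contained in it. Then either $Kx\not\subset A$, or $Kx$ meets some $T_i$, in which it cannot be contained.

\subsubsection{Additive upper bounds}

Until Section \ref{end}, we assume \textbf{A1}, \textbf{A2}, \textbf{A4} and
\begin{equation}\label{norm}
0\leqslant D(A)\leqslant|A| .
\end{equation}
Note that \textbf{A6} implies \textbf{A4}, by Theorem \ref{lind}. A bounded measurable function $f$ is called a \emph{majorant} if there are a finite set $K$ and a constant $C\geqslant 0$ such that, almost surely,
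\begin{equation}\label{maj}
D(A)\leqslant S_Af+C|\partial_KA|\qquad\text{for all finite }A\subset G .
\end{equation}
The constant $1$ is a majorant. By \eqref{norm} and \textbf{A4}, every majorant satisfies $\E(f\mid\I)\geqslant0$. We define
\[
\gamma=\operatorname{ess\,inf}\big\{\E(f\mid\I):f\text{ is a majorant}\big\},
\]
and choose a version with values in $[0,1]$ such that $\gamma(g\omega)=\gamma(\omega)$ everywhere. This definition does not involve the scheme.

\begin{lem}\label{l1}
We have $\limsup_FD(F)/|F|\leqslant\gamma$ a.s. Moreover, for every $\delta>0$, there is a majorant $f$ with $\E|f-\gamma|\leqslant\delta$.
\end{lem}

\begin{proof}
If $f,f'$ are majorants and $B$ is invariant, then $f\ind_B+f'\ind_{B^c}$ is a majorant. The family defining $\gamma$ is thus stable under minima, and there are majorants $f_m$ with $\E(f_m\mid\I)\downarrow\gamma$. By \eqref{maj} and \textbf{A4}, $\limsup_FD(F)/|F|\leqslant\E(f_m\mid\I)$ for each $m$. This proves the first assertion.

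Choose $m$ with $\E f_m\leqslant\E\gamma+\delta/2$. By \textbf{A4} and dominated convergence, there is a set $F$ such that $f=S_Ff_m/|F|$ is within $\delta/2$ of $\E(f_m\mid\I)$ in $L^1$. Then $\E|f-\gamma|\leqslant\delta$. Furthermore, by \eqref{bd},
\[
S_Af=\frac1{|F|}\sum_{k\in F}S_{kA}f_m\geqslant S_Af_m-\|f_m\|_\infty\,|\partial_{\{e\}\cup F^{-1}}A| ,
\]
so that $f$ is a majorant.
\end{proof}

\subsubsection{Packings of cheap tiles have a small density}

Fix $\eps\in(0,1)$ and put $\eta=\eps/6$. A finite non-empty set $T$ is \emph{cheap} at $\omega$ if
\[
D(T,\omega)\leqslant(\gamma(\omega)-\eps)|T| .
\]
Let $\xi$ be a countable family of i.i.d. uniform labels, defined on a separate space with probability $\P_\xi$. An \emph{$n$-packing} is a family $(T_i,T_i')_i$ of pairs of finite sets, depending measurably on $(\omega,\xi)$, with the following properties. We write $U=\bigcup_iT_i$.

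\begin{enumerate}[label=\textbf{P\arabic*}]
\item Each tile $T_i$ is cheap and has the form $Fc$, with $c\in G$ and $F$ in a finite non-random subset $\mathcal S$ of $\F_n$.
\item The sets $T_i'\subset T_i$ are pairwise disjoint, and $|T_i'|\geqslant(1-\eta)|T_i|$.
\item There is a measurable function $u:\Omega\to[0,1]$ such that $\P_\xi(g\in U)=u(g\omega)$ for all $g$.
\item Either \textbf{A3} holds, or the tiles $T_i$ are pairwise disjoint.
\end{enumerate}

\begin{lem}\label{l2}
For every $\delta>0$, there is $n$ such that every $n$-packing satisfies $\E u\leqslant2\delta/\eps$.
\end{lem}

\begin{proof}
Take a majorant $f$ with $\E|f-\gamma|\leqslant\delta$, and let $K,C$ be as in \eqref{maj}. Choose $n$ such that $C|\partial_KF|\leqslant\eta|F|$ for all $F\in\F_n$, and consider an $n$-packing.

\begin{steps}
\item If there is at least one tile, then $\gamma\geqslant\eps$, because $D\geqslant0$. In this case $0\leqslant\gamma-\eps+\eta\leqslant1$. Since $|T_i|\leqslant(1+2\eta)|T_i'|$, we get
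\begin{equation}\label{tile}
D(T_i)+C|\partial_KT_i|\leqslant(\gamma-\eps+\eta)|T_i|\leqslant(\gamma-\eps+3\eta)|T_i'|=\Big(\gamma-\frac\eps2\Big)|T_i'| .
\end{equation}

\item Fix a finite set $A$. Let $J=\{i:T_i\subset A\}$, which is finite by \textbf{P2}, and let $V=\bigcup_{i\in J}T_i$. We have $D(V)\leqslant\sum_{i\in J}D(T_i)$. This follows from \textbf{A2} if the tiles are disjoint. Otherwise, we write $V$ as a disjoint union of subsets of the $T_i$ and use \textbf{A2} and \textbf{A3}. Applying \eqref{maj} to $A\setminus V$, and then \eqref{bd} and \eqref{tile}, we obtain
\begin{align*}
D(A)&\leqslant D(V)+D(A\setminus V)\\
&\leqslant\sum_{i\in J}\big(D(T_i)+C|\partial_KT_i|\big)+S_{A\setminus V}f+C|\partial_KA|\\
&\leqslant\Big(\gamma-\frac\eps2\Big)|A\cap U|+S_{A\setminus V}f+C|\partial_KA| .
\end{align*}
In the last line, we used that $\sum_{i\in J}|T_i'|\leqslant|A\cap U|$, and that $\gamma\geqslant\eps$ unless $U$ is empty.

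\item Put $K'=\bigcup_{F\in\mathcal S}FF^{-1}$. A point $x$ of $(A\cap U)\setminus V$ lies in a tile which is not contained in $A$, and this tile is contained in $K'x$. Hence $x\in\partial_{K'}A$. It follows that
\[
D(A)\leqslant\sum_{g\in A}\Big[\ind_{g\notin U}f(g\omega)+\ind_{g\in U}\Big(\gamma(\omega)-\frac\eps2\Big)\Big]+\big(C+\|f\|_\infty\big)|\partial_{K\cup K'}A| .
\]

\item We integrate this inequality with respect to $\xi$. By \textbf{P3} and the invariance of $\gamma$, the function
\[
f'=(1-u)f+u\Big(\gamma-\frac\eps2\Big)
\]
is a majorant. The definition of $\gamma$ then gives
\[
\E\gamma\leqslant\E f'\leqslant\E\gamma+\E|f-\gamma|-\frac\eps2\,\E u ,
\]
which proves the lemma.\qedhere
\end{steps}
\end{proof}

\subsubsection{Construction of the packings}

\begin{lem}\label{l3}
If \emph{\textbf{A3}} or \emph{\textbf{A6}} holds, then $\liminf_FD(F)/|F|\geqslant\gamma$ a.s.
\end{lem}

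\begin{proof}
Let $B=\{\liminf_FD(F)/|F|<\gamma-\eps\}$. Fix $\delta>0$ and take $n$ as in Lemma \ref{l2}. It suffices to bound $\P(B)$ by a multiple of $\delta$, with a factor that depends neither on $\delta$ nor on $n$.

Tiles are selected in successive rounds. A round uses one set $F$ and its own labels $(\xi_c)_{c\in G}$. In this round, $c$ is \emph{active} if $\xi_c<\xi_{c'}$ for all $c'\in F^{-1}Fc$ different from $c$. The tiles $Fc$ with $c$ active are pairwise disjoint. A given $c$ is active with probability $1/|F^{-1}F|$, independently from one round to another.

In both constructions below, the acceptance of $Fc$ depends only on $c$ being active, on $Fc$ being cheap, and on the intersection of $Fc$ with earlier tiles. Define $g\xi$ by $(g\xi)_c=\xi_{cg}$ in each round. By \textbf{A1} and induction on the rounds, $Fc$ is accepted for $(g\omega,g\xi)$ if and only if $Fcg$ is accepted for $(\omega,\xi)$. As $g\xi$ is distributed like $\xi$, property \textbf{P3} holds with $u(\omega)=\P_\xi(e\in U)$.

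\begin{steps}
\item \emph{Suppose that} \textbf{A3} \emph{holds.} Let $(F^{(m)})_{m\geqslant1}$ list each element of the countable set $\F_n$ infinitely often, and put $U_0=\emptyset$. In round $m$, we accept $T=F^{(m)}c$ if $c$ is active, $T$ is cheap and $|T\cap U_{m-1}|\leqslant\eta|T|$. We then put $T'=T\setminus U_{m-1}$. The set $U_m$ is the union of $U_{m-1}$ and of the tiles accepted in round $m$.

For each $m$, the first $m$ rounds give an $n$-packing. Let $U_\infty=\bigcup_mU_m$ and $u_\infty=\P_\xi(e\in U_\infty)$. By Lemma \ref{l2} and monotone convergence, $\E u_\infty\leqslant2\delta/\eps$.

Now suppose that $F\in\F_n$ is cheap at $\omega$. With $\P_\xi$-probability one, $e$ is active in some round that uses $F$. In that round, either $F$ is accepted, or more than $\eta|F|$ of its points are already covered. Hence
\[
S_Fu_\infty(\omega)=\E_\xi|F\cap U_\infty|\geqslant\eta|F| .
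\]
On $B$, every collection $\F_{n'}$ with $n'\geqslant n$ contains a cheap set. The function $u_\infty$ is bounded, so it is good by \textbf{A4}. Therefore $\E(u_\infty\mid\I)\geqslant\eta$ a.s. on $B$, and
\[
\eta\,\P(B)\leqslant\E u_\infty\leqslant2\delta/\eps .
\]

\item \emph{Suppose that} \textbf{A6} \emph{holds.} For $N\geqslant n$, let $B_N$ be the event that one of $F_n,\ldots,F_N$ is cheap. These events increase with $N$, and their union contains $B$.

For $j=N,N-1,\ldots,n$ in this order, we run an infinite sequence of rounds with the set $F_j$. We accept $F_jc$ if $c$ is active and $F_jc$ is cheap and disjoint from all earlier tiles. This gives an $n$-packing, with $T_i'=T_i$.

Let $p_j$ be the probability, over $\omega$ and $\xi$, that $F_jc$ is accepted at stage $j$. It does not depend on $c$. Since the tiles are disjoint, $\E u=\sum_jp_j|F_j|$. If $F_i$ is cheap for some $n\leqslant i\leqslant N$, then almost surely it meets a tile $F_jc$ accepted at a stage $j\geqslant i$, possibly itself. In that case $c^{-1}\in F_i^{-1}F_j$. Consequently,
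\[
\P(B_N)\leqslant\sum_{j=n}^Np_j\Big|\bigcup_{i\leqslant j}F_i^{-1}F_j\Big|\leqslant C_0\,\E u\leqslant2C_0\delta/\eps ,
\]
and the same bound holds for $\P(B)$.
\end{steps}
In both cases $\P(B)=0$. Since $\eps$ is arbitrary, the lemma follows.
\end{proof}

\subsubsection{End of the proof}\label{end}

Lemmas \ref{l1} and \ref{l3} give the almost sure convergence under \eqref{norm}. We now remove this restriction. Put $f_0=D(\{e\})$, so that $D(A)\leqslant S_Af_0$.

\begin{enumerate}[label=\arabic*),wide,labelindent=0pt]
\item Here $D\geqslant0$. For an integer $M\geqslant1$, define
\[
D_M(A,\omega)=D\big(\{g\in A:f_0(g\omega)\leqslant M\},\omega\big).
\]
The process $D_M/M$ satisfies \textbf{A1-A3} and \eqref{norm}. Hence $D_M(F)/|F|$ converges a.s. to an invariant limit $\gamma_M$, which is nondecreasing in $M$ and does not depend on the scheme. With $r_M=\psi\ind_{\psi>M}$, we have
\[
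D_M(A)\leqslant D(A)\leqslant D_M(A)+S_Ar_M .
\]
The function $r_M$ is good, being the difference of $\psi$ and a bounded function. Therefore
\[
\gamma_M\leqslant\liminf_F\frac{D(F)}{|F|}\leqslant\limsup_F\frac{D(F)}{|F|}\leqslant\gamma_M+\E(r_M\mid\I)\quad\text{a.s.}
\]
Letting $M\to\infty$ gives the almost sure convergence to $\lim_M\gamma_M$. The convergence also holds in $L^1$, because the averages $S_F\psi/|F|$ are uniformly integrable.

\item The process $\widetilde D(A)=D(A)-S_Af_0$ is nonpositive and satisfies \textbf{A1-A2}. A maximum of subadditive processes is subadditive, so
\[
A\longmapsto|A|+\max\big(\widetilde D(A)/M,\,-|A|\big)
\]
satisfies \textbf{A1-A2} and \eqref{norm}. Hence, for each integer $M\geqslant 1$, the sequence $\max(\widetilde D(F_j)/|F_j|,-M)$ converges a.s. to an invariant limit $\lambda_M$ which does not depend on $(F_j)$. It follows that $\widetilde D(F_j)/|F_j|\to\inf_M\lambda_M$ a.s. Since $f_0$ is good by Theorem \ref{lind}, the proof is complete.\hfill$\square$
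\end{enumerate}

\subsection{Proof of Proposition \ref{temp}}

Let $\ell_0=1$ and $\ell_j=4^{j+1}\ell_{j-1}$. For odd $j$, take $F_j=\{0,\ldots,\ell_j-1\}$. For even $j$, add to this interval the points $\ell_j,2\ell_j,\ldots,2^j\ell_j$. As $2^j/\ell_j\to0$, this is a F\o lner sequence. The sets $F_i$ with $i<j$ lie in $[0,\Delta]$, where $\Delta=2^{j-1}\ell_{j-1}$. Hence
\[
\Big|\bigcup_{i<j}(F_j-F_i)\Big|\leqslant\ell_j+(2^j+1)(\Delta+1)\leqslant2|F_j| ,
\]
and the sequence is tempered.

Let $D(A)$ be the least number of points of $A$ left uncovered by a family of disjoint subsets of $A$, each of which is a translate of some $F_j$ with $j$ even. This process satisfies \textbf{A1-A2} and \eqref{norm}, and $D(F_j)=0$ for even $j$.

For even $j$, the set $F_j-F_j$ contains all integers of absolute value at most $2^j\ell_j$, and $F_j$ has diameter $2^j\ell_j$. An interval of $\ell$ points thus contains at most $\ell/(2^j\ell_j)$ disjoint translates of $F_j$, and these cover at most $2^{1-j}\ell$ points. Summing over even $j\geqslant 2$ gives $2\ell/3$. Therefore $D(F_i)\geqslant|F_i|/3$ for odd $i$.\hfill$\square$

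\subsection{Proof of Theorem \ref{dich}}

\begin{steps}
\item \emph{Suppose that $\T$ is thin.} By the theorem of Dilworth (1950), a partially ordered set whose antichains have at most $w$ elements is a union of $w$ chains. We apply it to the shapes of $\T_n$. A chain on which the smallest coordinate is bounded contains no shape of $\T_{n'}$ for large $n'$, and may be ignored.

For any other chain, list the points of $\T_n$ whose shape belongs to it as $t^1,t^2,\ldots$, with nondecreasing shapes. Then $\min t^j\to\infty$, and $t_a^i<2t_a^j$ for $i\leqslant j$ and all $a$. Hence
\[
\Big|\bigcup_{i\leqslant j}(R_{t^j}-R_{t^i})\Big|\leqslant3^d|t^j| .
\]
By point 2) of Theorem \ref{main}, we have convergence along each of these finitely many sequences, with a common limit. This proves ii) and iii). Theorem \ref{lind} gives iv) in the same way.

\item \emph{Suppose that $\T$ is not thin.} We claim that, for all $n\geqslant2$ and $\alpha>0$, there are an action of $\Z^d$ and a function $f\geqslant0$ such that
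\begin{equation}\label{claim}
\E f\leqslant\alpha,\qquad\P\big(S_{R_t}f\geqslant|t|\ \text{ for some }t\in\T_n\big)\geqslant1/2 .
\end{equation}
Take a long list of points of $\T_n$ with pairwise incomparable shapes. Color each pair of the list by two coordinates, one in which the shape strictly increases and one in which it strictly decreases. By Ramsey's theorem, we may assume that all pairs have the same color, say $(1,2)$. Keeping every second point, we obtain $t^1,\ldots,t^k\in\T_n$, with $k$ as large as we wish, such that $a_i=\lfloor\log_2t_1^i\rfloor\geqslant1$ and $b_i=\lfloor\log_2t_2^i\rfloor\geqslant1$ satisfy
\[
a_{i+1}\geqslant a_i+2,\qquad b_{i+1}\leqslant b_i-2 .
\]

Fix $q>\max(a_k,b_1)$. Let $v\in\Z^d$ act on $(\Z/2^q\Z)^2$, with the uniform measure, as the translation by $(v_1,v_2)$. Denote by $x[a]$ the coefficient of $2^a$ in the binary expansion of $x$, and put
\[
\Theta=\{(x,y):x[a_j]=y[b_j]=1\ \text{for all }j\},\qquad\varphi=2^{k+3}\ind_\Theta .
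\]
Then $\E\varphi=2^{3-k}$. Let $E_i$ be the set of points $(x,y)$ such that
\[
x[a_j]=1\ \ (j\geqslant i),\qquad y[b_j]=1\ \ (j\leqslant i),\qquad x[a_i-1]=y[b_i-1]=0,
\]
and such that $x[a_{i-1}]=0$ if $i\geqslant2$. These sets are pairwise disjoint, and each has probability at least $2^{-k-4}$.

Let $(x,y)\in E_i$. Since $t_1^i\geqslant2^{a_i}$, the set $x+\{0,\ldots,t_1^i-1\}$ contains the $2^{a_i-1}$ residues that have the same digits as $x$ in positions $a\geqslant a_i$ and the digit $1$ in position $a_i-1$. Their number exceeds $t_1^i/4$, and a fraction $2^{-(i-1)}$ of them have the digit $1$ in all the positions $a_j$. The same holds for $y$, with the fraction $2^{-(k-i)}$. Hence
\[
S_{R_{t^i}}\varphi\geqslant2^{k+3}\cdot\frac{2^{-(k-1)}}{16}\,|t^i|=|t^i|\quad\text{on }E_i .
\]
Take the product of $m=\lceil2^{k+4}/k\rceil$ copies of this action, and let $f$ be the sum of the $m$ copies of $\varphi$. The probability in \eqref{claim} is at least $1-(1-k2^{-k-4})^m\geqslant1-\mathrm e^{-1}$. Moreover $\E f\leqslant2^7/k+2^{3-k}$, which is smaller than $\alpha$ for large $k$. This proves the claim.

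\item Apply \eqref{claim} with $\alpha=2^{-n}$ for each $n\geqslant2$. Form the product of these actions and let $f$ be the sum of the corresponding functions. Then $\E f\leqslant1/2$. By independence, infinitely many of the events in \eqref{claim} occur almost surely, so that $\limsup S_{R_t}f/|t|\geqslant1$ a.s. along $\T$. Hence iv) fails.

The process $D(A)=(|A|-S_Af)^+$ satisfies \textbf{A1-A2} and \eqref{norm}, and $\liminf D(R_t)/|t|=0$ a.s. along $\T$. However, $\E D(R_t)/|t|\geqslant1-\E f\geqslant1/2$ for all $t$. By dominated convergence, $D(R_t)/|t|$ cannot converge almost surely. Hence iii) and ii) fail.\hfill$\square$
\end{steps}

\subsection{Proof of Proposition \ref{strong}}

For $k\geqslant100$, define
\[
a_k=\frac1{k\log k\,(\log\log k)^2},\quad N_k=\lfloor\log k\rfloor,\quad\ell_k=k!,\quad M_k=N_k\ell_k^d,\quad p_k=\frac{a_k}{M_k} .
\]
We have $\sum_ka_k<\infty$, $\sum_ka_k\log N_k=\infty$ and $a_k\mathrm e^{N_k}\leqslant1$. Let $(\zeta_{k,v})_{k\geqslant100,\,v\in\Z^d}$ be independent Bernoulli variables with $\E\zeta_{k,v}=p_k$. With $Q_k=\{0,\ldots,\ell_k-1\}^d$, put
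\[
D(A)=-\sum_kM_k\sum_{v\in\Z^d}\zeta_{k,v}\,\ind_{v+Q_k\subset A} .
\]

\begin{steps}
\item For a given $A$, only finitely many indicators are non-zero, so $D(A)$ is bounded. Point i) follows from the inequality
\[
\ind_{Q\subset A\cup B}+\ind_{Q\subset A\cap B}\geqslant\ind_{Q\subset A}+\ind_{Q\subset B} .
\]

\item Only the indices $k$ with $\ell_k\leqslant\min t$ contribute to $D(R_t)$, each through at most $|t|$ variables. For these indices, $x_k=M_k/|t|\leqslant N_k$. Since the intervals $[\ell_k^d,M_k)$ are pairwise disjoint, $x_k\leqslant1$ for all of them but at most one. Summing over these indices, we get
\[
\log\E\exp\frac{|D(R_t)|}{|t|}\leqslant\sum_k|t|p_k(\mathrm e^{x_k}-1)\leqslant\sum_ka_k\mathrm e^{x_k}\leqslant1+\mathrm e\sum_{k\geqslant100}a_k .
\]
This proves ii).

\item Fix an integer $b\geqslant1$ and let $H_k=\{t:\min t\geqslant\ell_k,\ |t|\leqslant M_k/b\}$. Put $\rho_k=N_k/(2^{d-2}b)$, and let $k$ be large enough for $\rho_k\geqslant2$. The set $H_k$ contains every $t$ such that
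\[
\ell_k\leqslant t_1\leqslant\rho_k\ell_k/2,\qquad\ell_k\leqslant t_2\leqslant\rho_k\ell_k^2/t_1,\qquad\ell_k\leqslant t_a<2\ell_k\quad(a\geqslant3).
\]
For each such $t_1$, there are at least $\rho_k\ell_k^2/(2t_1)$ values of $t_2$. Hence $|H_k|\geqslant\ell_k^d(\rho_k/2)\log(\rho_k/2)$, and $\sum_kp_k|H_k|=\infty$.

By the second Borel--Cantelli lemma, there are almost surely infinitely many pairs $(k,t)$ with $t\in H_k$ and $\zeta_{k,t-(\ell_k,\ldots,\ell_k)}=1$. For such a pair, $D(R_t)\leqslant-M_k\leqslant-b|t|$. Each $H_k$ is finite, so $\min t\to\infty$ along these pairs. As $b$ is arbitrary, the lower limit is $-\infty$. By ii) and Fatou's lemma, an almost sure limit would be finite, and iii) follows.\hfill$\square$
\end{steps}

\subsection{Proof of Theorem \ref{smb}}

Since $G$ is infinite, a given finite set belongs to only finitely many collections $\F_n$. Fix $\lambda\in(0,1)$. By the summability assumption, we can choose $n$ such that
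\[
\sum_{F\in\F_n}|F|\,\mathrm e^{-\lambda|F|}\leqslant\lambda .
\]
We use two types of tiles: singletons, with penalty $\log(1/\lambda)$, and sets $Fc$ with $F\in\F_n$, with penalty $\lambda|F|$. A \emph{labelled tile} is a tile $T$ together with a pattern $y\in E^T$. Its weight is $-\log\mu_T(y)$ plus the penalty of $T$, and is nonnegative.

\begin{steps}
\item Let $D_\lambda(A)$ be the infimum of the total weight of a finite family of tiles covering $A$, each tile $T$ being labelled by $X_T$. This process satisfies \textbf{A1-A3}. It satisfies \textbf{A5} with $\psi=L(\{e\})+\log(1/\lambda)$. By Theorem \ref{main}, $D_\lambda(F)/|F|$ converges a.s. to a finite invariant limit $\gamma_\lambda$. Covering $F$ by itself gives
\begin{equation}\label{low}
D_\lambda(F)\leqslant L(F)+\lambda|F|,\qquad F\in\F_n .
\end{equation}

\item For $x\in E^A$, let $w_A(x)$ be the infimum of the total weight of a finite family of labelled tiles which covers $A$ and agrees with $x$ on $A$. Then $w_A(X_A)\leqslant D_\lambda(A)$.

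In this infimum we may keep only minimal covers, in which each tile contains a point of $A$ lying in no other tile. Such a cover determines $x$. It can be described by assigning to each $a\in A$ either nothing or one labelled tile containing $a$. The sum of $\mathrm e^{-\text{weight}}$ over the labelled tiles containing $a$ equals $\lambda+\sum_{F\in\F_n}|F|\mathrm e^{-\lambda|F|}\leqslant2\lambda$. Therefore
\[
\sum_{x\in E^A}\mathrm e^{-w_A(x)}\leqslant(1+2\lambda)^{|A|}\leqslant\mathrm e^{2\lambda|A|} .
\]

\item Following the coding argument of Barron (1985), we sum $\mu_A(x)$ over the patterns with $\mu_A(x)<\mathrm e^{-w_A(x)-3\lambda|A|}$, and obtain
\[
\P\big(L(A)>D_\lambda(A)+3\lambda|A|\big)\leqslant\mathrm e^{-\lambda|A|} .
\]
By the Borel--Cantelli lemma, this event occurs a.s. for only finitely many $A\in\F_1$. Together with \eqref{low}, this gives
\[
\gamma_\lambda-\lambda\leqslant\liminf_F\frac{L(F)}{|F|}\leqslant\limsup_F\frac{L(F)}{|F|}\leqslant\gamma_\lambda+3\lambda\quad\text{a.s.}
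\]
Letting $\lambda\to0$ along a sequence proves the almost sure convergence to an invariant limit.

\item Put $h=L(\{e\})$. The same coding argument, applied to the product of the one-site marginals, gives $\P(L(F)>S_Fh+s)\leqslant\mathrm e^{-s}$ for $s>0$. The ratios $L(F)/|F|$ are thus uniformly integrable, and they converge in $L^1$. Their means are the entropies per site, which identifies the mean of the limit.

For unrestricted boxes and finite $E$, the function $h$ is bounded and \textbf{A4} follows from Theorem \ref{dz}. The summability assumption holds because $|t|\geqslant(t_1+\cdots+t_d)/d$.\hfill$\square$
\end{steps}

\subsection{Additive ergodic theorems used in the proofs}

The first result is Theorem 1.2 of Lindenstrauss (2001). The second is due to Dunford (1951) and Zygmund (1951); see Krengel (1985), Section 6.1. Neither requires ergodicity.

\begin{theo}\label{lind}
Let a countable amenable group act on a probability space by measure-preserving maps, and let $(F_j)$ be a tempered F\o lner sequence. For every integrable $f$, $S_{F_j}f/|F_j|\to\E(f\mid\I)$ almost surely.
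\end{theo}

\begin{theo}\label{dz}
Let $\Z^d$ act on a probability space by measure-preserving maps. If $\E\big[|f|(\log^+|f|)^{d-1}\big]<\infty$, then $S_{R_t}f/|t|\to\E(f\mid\I)$ almost surely as $\min t\to\infty$.
\end{theo}

\section*{References}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}\small
\item Akcoglu, M. A., \& Krengel, U. (1981). Ergodic theorems for superadditive processes. \emph{J. Reine Angew. Math.}, 323, 53--67.
\item Barron, A. R. (1985). \emph{Logically smooth density estimation}. PhD thesis, Stanford University.
\item C\'ordoba, A., \& Fefferman, R. (1975). A geometric proof of the strong maximal theorem. \emph{Ann. of Math.}, 102, 95--100.
\item Dal Maso, G., \& Modica, L. (1986). Nonlinear stochastic homogenization and ergodic theory. \emph{J. Reine Angew. Math.}, 368, 28--42.
\item de Possel, R. (1936). Sur la d\'erivation abstraite des fonctions d'ensemble. \emph{J. Math. Pures Appl.}, 15, 391--409.
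\item Dilworth, R. P. (1950). A decomposition theorem for partially ordered sets. \emph{Ann. of Math.}, 51, 161--166.
\item Dooley, A. H., Golodets, V. Ya., \& Zhang, G. (2014). Sub-additive ergodic theorems for countable amenable groups. \emph{J. Funct. Anal.}, 267, 1291--1320.
\item Dooley, A. H., \& Zhang, G. (2015). Local entropy theory of a random dynamical system. \emph{Mem. Amer. Math. Soc.}, 233(1099).
\item Dunford, N. (1951). An individual ergodic theorem for non-commutative transformations. \emph{Acta Sci. Math. (Szeged)}, 14, 1--4.
\item Franchi, G., \& Truquet, L. (2024). Theory and inference for multivariate autoregressive binary models with an application to absence-presence data in ecology. arXiv:2407.10260.
\item Grimmett, G. R. (1976). On the number of clusters in the percolation model. \emph{J. London Math. Soc.}, 13, 346--350.
\item Hamdan, D., Parry, W., \& Thouvenot, J.-P. (2007). Shannon entropy for stationary processes and dynamical systems. arXiv:math/0701229.
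\item Katznelson, Y., \& Weiss, B. (1982). A simple proof of some ergodic theorems. \emph{Israel J. Math.}, 42, 291--296.
\item Kingman, J. F. C. (1968). The ergodic theory of subadditive stochastic processes. \emph{J. Roy. Statist. Soc. Ser. B}, 30, 499--510.
\item Krengel, U. (1985). \emph{Ergodic theorems}. De Gruyter.
\item Krengel, U., \& Pyke, R. (1987). Uniform pointwise ergodic theorems for classes of averaging sets and multiparameter subadditive processes. \emph{Stochastic Process. Appl.}, 26, 289--296.
\item Lindenstrauss, E. (2001). Pointwise theorems for amenable groups. \emph{Invent. Math.}, 146, 259--295.
\item Nguyen, X.-X. (1979). Ergodic theorems for subadditive spatial processes. \emph{Z. Wahrsch. Verw. Gebiete}, 48, 159--176.
\item Ornstein, D., \& Weiss, B. (1983). The Shannon--McMillan--Breiman theorem for a class of amenable groups. \emph{Israel J. Math.}, 44, 53--60.
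\item Ornstein, D., \& Weiss, B. (1987). Entropy and isomorphism theorems for actions of amenable groups. \emph{J. Analyse Math.}, 48, 1--141.
\item Pogorzelski, F. (2013). Almost-additive ergodic theorems for amenable groups. \emph{J. Funct. Anal.}, 265, 1615--1666.
\item Smythe, R. T. (1973). Strong laws of large numbers for $r$-dimensional arrays of random variables. \emph{Ann. Probab.}, 1, 164--170.
\item Smythe, R. T. (1976). Multiparameter subadditive processes. \emph{Ann. Probab.}, 4, 772--782.
\item Steele, J. M. (1989). Kingman's subadditive ergodic theorem. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 25, 93--98.
\item Stokolos, A. M. (1988). On the differentiation of integrals of functions from $L\varphi(L)$. \emph{Studia Math.}, 88, 103--120.
\item Zygmund, A. (1951). An individual ergodic theorem for non-commutative transformations. \emph{Acta Sci. Math. (Szeged)}, 14, 103--110.
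\end{list}

\end{document}
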